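\documentclass{amsart}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\colim}{colim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\Zp}{\Z_{(p)}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
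\newcommand{\cU}{\mathcal{U}}
\newcommand{\on}{\textup{ on }}

\begin{document}

\title[Non-realizable comodules]{Non-realizable comodules and the limits
of algebraicity in chromatic homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that, if $E$ is a Landweber exact homology theory of height $n$
at a prime $p\geq 5$, then every $E_{*}E$-comodule is the homology of a
spectrum if and only if $n^{2}+n<2p$.  We also show, at every prime,
that the $E(n)$-local and $K(n)$-local stable homotopy categories are
not algebraic triangulated categories when $n^{2}+n>2p$.  Thus the
quadratic bound in Franke's algebraicity theorem is correct up to an
additive constant.  Both results come from a theorem in commutative
algebra, proved with algebraic $K$-theory: over a power series ring of
mixed characteristic and dimension greater than $2p$, the first
$p$-torsion class in Mac~Lane cohomology acts nontrivially on some
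module of finite length.
\end{abstract}

\maketitle

\section*{Introduction}

Suppose $p$ is a prime and $E$ is a ring spectrum whose coefficient ring
is a Landweber exact $BP_{*}$-algebra of height $n$, where
$1\leq n<\infty$.  An $E_{*}E$-comodule is said to be
\textbf{realizable} if it is isomorphic to $E_{*}X$ for some spectrum
$X$.  Hovey and Strickland~\cite{HS} proved that the category of
$E_{*}E$-comodules depends only on $n$ and $p$, and that every finitely
presented comodule is an iterated extension of suspensions of the
comodules $E_{*}/I_{j}$.  Their equivalences are compatible with the
functors $E_{*}\otimes_{BP_{*}}(-)$, so they preserve realizability.

One studies this category because it approximates the $E(n)$-local
stable homotopy category, and there are two basic questions about the
quality of the approximation.  Is every comodule realizable?  And can
the abelian category be replaced by a triangulated category of chain
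complexes that agrees with the topological one?  A triangulated category
is called \textbf{algebraic} if it is equivalent, as a triangulated
category, to the homotopy category of a pretriangulated differential
graded category~\cite{Keller}.  The second question is then whether the
$E(n)$-local category is algebraic.  Here is some of what is known.

\begin{example}\label{ex-known}
\begin{enumerate}
\item[(a)] Bousfield~\cite{Bousfield} classified $E(1)$-local spectra at
odd primes in algebraic terms.  In particular, every comodule is
realizable in this case.
\item[(b)] Franke~\cite{Franke} asserted that, if $n^{2}+n<2p-2$, then
the $E(n)$-local category is equivalent to a derived category of
periodic complexes of comodules, compatibly with homology.
Patchkoria~\cite{Patchkoria} found a gap in the argument.  Barthel,
Schlank, and Stapleton~\cite{BSS} proved an asymptotic version,
Pstr\k{a}gowski~\cite{Pstragowski} constructed the equivalence for
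$p>n^{2}+n+1$, and Patchkoria and Pstr\k{a}gowski~\cite{PP} constructed
it in Franke's whole range.  Their equivalence is triangulated when
$n^{2}+n\leq 2p-6$.
\item[(c)] At $p=2$ the $E(n)$-local category is not algebraic, because
the identity of the localized Moore spectrum has order $4$.
Schwede~\cite{Schwede} proved that the whole $p$-local stable homotopy
category is not algebraic at any prime.
\item[(d)] Nave~\cite{Nave} proved that the Smith--Toda complex
$V((p+1)/2)$ does not exist for $p\geq 7$, using the elements of order
$p$ in the Morava stabilizer group of height $p-1$.  In the other
direction, the recent preprint~\cite{OpenAI} realizes each
$BP_{*}/I_{n}$ at some prime depending on $n$.
\end{enumerate}
\end{example}

The bound in~(b) is there to make certain obstruction groups vanish.  By
itself it gives no reason to think that the obstructions are ever
nonzero, and we know of no earlier negative result for $p>n+1$.  So one
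might hope that the correct bound is linear in $n$.  The main result of
this paper is that it is quadratic.  We prove the following theorem as
Theorem~\ref{thm-realize} and Proposition~\ref{prop-positive}.

\begin{main}\label{main-A}
Suppose $E$ is Landweber exact of height $n$ at the prime $p$.
\begin{enumerate}
\item[(a)] If $n^{2}+n>2p$, then there is a finitely presented
$E_{*}E$-comodule that is not realizable.  It can be chosen to be an
iterated extension of suspensions of $E_{*}/I_{n}$.
\item[(b)] If $n^{2}+n<2p$ and $p$ is odd, then every $E_{*}E$-comodule
is realizable.
\end{enumerate}
In particular, for $p\geq 5$, every $E_{*}E$-comodule is realizable if
and only if $n^{2}+n<2p$.
\end{main}

Part~(b) is a standard consequence of the known vanishing line, and the
new statement is part~(a).  It applies, for example, to $n=3$ and $p=5$,
where the stabilizer group has no $p$-torsion and $E_{*}/I_{3}$ is
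realized by $V(2)$.

Part~(a) already rules out any equivalence of Franke's kind when
$n^{2}+n>2p$, triangulated or not, because every comodule is the
homology of a periodic complex.  Our second result, which is
Theorem~\ref{thm-algebraic}, rules out all algebraic models, including
ones that have nothing to do with comodules.

\begin{main}\label{main-B}
Suppose $n^{2}+n>2p$.  Then no thick subcategory of the stable homotopy
category that contains the Morava $E$-theory spectrum $E_{n}$ is
algebraic.  In particular, the $E(n)$-local and $K(n)$-local stable
homotopy categories are not algebraic.
\end{main}

Together with Example~\ref{ex-known}(b), this decides whether the
$E(n)$-local category is algebraic for all but at most one height at
each prime $p\geq 5$.

The first obstruction to realizing a module over a suitably sparse ring
spectrum is given by a class $\rho$ of degree $2p$ in topological
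Hochschild cohomology.  Such a class assigns to each module $V$ an
$\Ext$ class $\rho(V)$.  It is easy to see that $\rho\neq 0$ in our
situation, since its restriction to $\Z$ is essentially $v_{1}$.  But
that is equally true in the algebraic range, where $\rho(V)$ is always
zero.  The difficulty is to find a single module that detects $\rho$.
The following theorem, which is Theorem~\ref{thm-detect}, does this.

\begin{main}\label{main-C}
Let $A=W(k)[[y_{1},\dotsc,y_{d-1}]]$, where $k$ is a perfect field of
characteristic $p$ and $d>2p$.  Suppose $\rho\in\THH^{2p}(A;A)$ has
nonzero restriction to $\THH^{2p}(\Z;A)\cong A/p$.  Then there is an
$A$-module $V$ of finite length such that
$\rho(V)\in\Ext^{2p}_{A}(V,V)$ is nonzero.
\end{main}

The module $V$ comes from algebraic $K$-theory.  B\"okstedt showed that
the first $p$-torsion in $\THH_{*}(\Z)$ is the trace of an element of
$K_{2p-1}(\Z)$.  We multiply this element by infinitesimal units, and
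then apply one boundary map for each variable $y_{i}$, as in Bass's
fundamental theorem.  The result is a class in $K_{0}$, represented by
modules of finite length together with infinitesimal deformations, and
its trace pairs nontrivially with $\rho$.

To apply Theorem~\ref{main-C}, we observe that the ring of operations on
$E_{n}$ coming from a small open subgroup of the stabilizer group is
nearly a commutative power series ring of dimension $n^{2}+n$.  We make
this precise by taking an ultraproduct over the subgroups, a device
borrowed from Scholze's form of the patching method~\cite{Scholze}.  In
contrast with~\cite{BSS}, the prime stays fixed.

\begin{remark}
A few cases are not decided here.  Theorem~\ref{main-A} covers every
pair $(p,n)$ except $(2,1)$ and $(3,2)$; the latter is the only solution
of $n^{2}+n=2p$.  At odd primes, we do not determine whether the
$E(n)$-local category is algebraic when $2p-4\leq n^{2}+n\leq 2p$.  Our
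comodules are also not explicit, and we make no claim about
differentials in the Adams--Novikov spectral sequence of the local
sphere.
\end{remark}

Throughout the paper we write $q=2p-2$.

\section{Traces}\label{sec-traces}

In this section, we collect the facts about topological Hochschild
homology and algebraic $K$-theory that we need.  None of them is new.

From now on, a ring spectrum means an associative ($A_{\infty}$) ring
spectrum.  We identify rings and modules with their Eilenberg--Mac~Lane
spectra.  Modules are left modules, tensor products are derived, and a
$B$-bimodule is a module spectrum over $B^{e}=B\wedge B^{\mathrm{op}}$.
A module over a commutative ring is regarded as a symmetric bimodule.

\begin{definition}\label{defn-THH}
Suppose $B$ is a ring spectrum and $N$ and $\omega$ are $B$-bimodules.
We put $\THH(B;N)=N\otimes_{B^{e}}B$, and we let $\THH^{j}(B;\omega)$ be
the group of homotopy classes of bimodule maps
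$\rho\colon B\to\Sigma^{j}\omega$.  The \textbf{value} of $\rho$ on a
$B$-module $M$ is the map
\[
\rho(M)=\rho\otimes_{B}M\colon M\to\Sigma^{j}\omega\otimes_{B}M.
\]
The \textbf{cap product}
\[
\rho\cap(-)\colon\THH_{i}(B;N)\to\THH_{i-j}(B;N\otimes_{B}\omega)
\]
is the map induced by the map of coefficients $N\otimes_{B}\rho$.
\end{definition}

For ordinary rings and bimodules these groups are Mac~Lane homology and
cohomology~\cite{PW}.  A ring map $f\colon B'\to B$ gives a restriction
map $f^{*}$ in cohomology and a map $f_{*}$ in homology, and
$\rho\cap f_{*}z=f_{*}(f^{*}\rho\cap z)$.

By B\"okstedt's calculation~\cite{Bokstedt,FP}, we have
$\THH_{2i-1}(\Z)\cong\Z/i$ and $\THH_{2i}(\Z)=0$ for $i>0$.  So the
universal coefficient theorem gives
\[
\THH^{2p}(\Z;N)\cong N/p\quad\text{and}\quad\THH_{2p}(\Z;N)\cong N[p]
\]
for any abelian group $N$, where $N[p]$ is the subgroup killed by $p$.
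The cap product of $\THH^{2p}(\Z;\Z)\cong\THH^{2p}(\Z;\Fp)$ with
$\THH_{2p}(\Z;\Fp)$ is the Kronecker pairing, which is perfect.  We fix
generators
\[
\gamma\in\THH^{2p}(\Z;\Z)\quad\text{and}\quad\mu\in\THH_{2p}(\Z;\Fp)
\]
with $\gamma\cap\mu=1$, and we let $\lambda_{1}\in\THH_{2p-1}(\Z)$ be
the Bockstein of $\mu$.  Given $a\in N$, we write $a\gamma$ for the
corresponding element of $\THH^{2p}(\Z;N)$.  If $N$ is an ordinary
module over a commutative ring $B$ and $h\in N[p]$, we write
$h\mu\in\THH_{2p}(B;N)$ for the image of $\mu$ under the maps $\Z\to B$
and $h\colon\Fp\to N$.  The projection formula above has the following
consequence.

\begin{lemma}\label{lem-cap}
Suppose $B$ is a commutative ring, $N$ is an ordinary $B$-module, and
$\rho\in\THH^{2p}(B;B)$ restricts to $a\gamma$ on $\Z$.  Then
$\rho\cap h\mu=ah$ in $\THH_{0}(B;N)=N$ for all $h\in N[p]$.  \qed
\end{lemma}

If $P$ is a perfect $B$-module, then any map
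$\phi\colon P\to N\otimes_{B}P$ has a \textbf{trace} in $\THH_{0}(B;N)$.
This trace is additive in $\phi$ and natural in the bimodule $N$.

Now suppose $B$ is a commutative ring and $f=(f_{1},\dotsc,f_{s})$ is a
sequence of elements of $B$.  Let $\Gamma_{f}B$ be the tensor product of
the fibers of the maps $B\to B[1/f_{i}]$.  We write $K(B\on f)$ for the
nonconnective $K$-theory spectrum of the category of perfect complexes
$P$ for which $\Gamma_{f}B\otimes_{B}P\to P$ is an equivalence.  The
topological Hochschild homology of this category maps to that of all
perfect complexes with coefficients in
$\Hom(-,\Gamma_{f}B\otimes_{B}-)$, which is $\THH(B;\Gamma_{f}B)$ by
Morita invariance.  So the Dennis trace gives a map
\[
\tr\colon K(B\on f)\to\THH(B;\Gamma_{f}B),
\]
natural in $B$ and $f$.  It has the following standard properties; see
\cite{TT} and~\cite{BM} for localization and~\cite{BGT} for products.

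\begin{proposition}\label{prop-trace}
Suppose $B$ is a commutative ring.
\begin{enumerate}
\item[(a)] The map $\tr$ takes $[P]\in K_{0}(B\on f)$ to the trace of
the canonical equivalence $P\to\Gamma_{f}B\otimes_{B}P$.
\item[(b)] For $g\in B$, the map $\tr$ carries the fiber sequence
\[
K(B\on(f,g))\to K(B\on f)\to K(B[1/g]\on f)
\]
to the one obtained by applying $\THH(B;-)$ to
\[
\Gamma_{(f,g)}B\to\Gamma_{f}B\to\Gamma_{f}B[1/g].
\]
Here we identify $\THH(B[1/g];N)$ with $\THH(B;N)$ when $N$ is a
$B[1/g]$-module.
\item[(c)] When $f$ is empty, $\tr\colon K_{*}(B)\to\THH_{*}(B)$ is a
ring homomorphism.  It takes the class $\{u\}\in K_{1}(B)$ of a unit $u$
to $u^{-1}du\in\Omega^{1}_{B}=\THH_{1}(B)$.
\end{enumerate}
\end{proposition}

Finally, we need some calculations.  Here and below, $\eps^{2}=0$.

\begin{theorem}\label{thm-K-input}
Let $p$ be any prime.
\begin{enumerate}
\item[(a)] There is an element $\lambda\in K_{2p-1}(\Z)$ with
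$\tr\lambda=\lambda_{1}$.
\item[(b)] The map of relative groups
$K_{2p}(\Z[\eps],(\eps))\to K_{2p}(\Q[\eps],(\eps))$ is zero.
\end{enumerate}
\end{theorem}

Part~(a) is due to B\"okstedt, and is~\cite[Theorem~1.1]{Rognes}.
Part~(b) holds because the source is finite~\cite{AGH} and the target is
a rational vector space~\cite{Weibel}.

\section{The first obstruction}\label{sec-obstruction}

In this section, we attach a class $\rho_{R}$ to a sparse ring spectrum
$R$.  We show that its values on modules obstruct realizability and
depend only on the triangulated category of $R$-modules.  This is a
variant of the theory of Benson, Krause, and Schwede~\cite{BKS} and of
Sagave~\cite{Sagave}; we give direct proofs of the statements we use.

\begin{definition}\label{defn-sparse}
A $p$-local ring spectrum $R$ is \textbf{sparse} if $\pi_{i}R=0$ for
$0<|i|<q$ and $\pi_{q}R$ is flat as a right $\pi_{0}R$-module.
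\end{definition}

Suppose $R$ is sparse, and put $\Lambda=\pi_{0}R$, $\omega=\pi_{q}R$,
and $\tilde{R}=\tau_{\geq 0}R$.  Let $Q$ be the fiber of the
multiplication $\Lambda\otimes_{\tilde{R}}\Lambda\to\Lambda$, so that
$Q$ is a $\Lambda$-bimodule.  The multiplication splits the second map
in the cofiber sequence
\[
\Lambda\otimes_{\tilde{R}}\tau_{\geq q}R\to\Lambda\to
\Lambda\otimes_{\tilde{R}}\Lambda.
\]
Hence $\pi_{i}Q=0$ for $i\leq q$, and the boundary map identifies
$\pi_{q+1}Q$ with the bimodule $\omega$.  Since $q+2=2p$, we can define
\[
\rho_{R}\in\THH^{2p}(\Lambda;\omega)
\]
to be the composite $\Lambda\to\Sigma Q\to\Sigma^{q+2}\omega$.  This
class is natural for maps of sparse ring spectra.

We write $\langle R\rangle$ for the triangulated subcategory generated
by $R$ in the homotopy category of $R$-modules.

\begin{proposition}\label{prop-obstruction}
Suppose $R$ is sparse and $M$ is an ordinary $\Lambda$-module that has a
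resolution by finitely generated free modules.
\begin{enumerate}
\item[(a)] Suppose there is an $R$-module $N$ such that
$\pi_{0}N\cong M$, the groups $\pi_{i}N$ vanish for $0<i<q$, and
$\omega\otimes_{\Lambda}\pi_{0}N\to\pi_{q}N$ is an isomorphism.  Then
$\rho_{R}(M)=0$.
\item[(b)] Suppose $R'$ is a ring spectrum and there is a triangulated
equivalence $\langle R\rangle\simeq\langle R'\rangle$ taking $R$ to
$R'$.  Use it to identify $\pi_{*}R$ with $\pi_{*}R'$.  Then $R'$ is
sparse and $\rho_{R}(M)=\rho_{R'}(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We describe $\rho_{R}(M)$ in terms of exact triangles.  Let $F_{*}\to M$
be a resolution by finitely generated free modules, let $Z_{i}$ be the
kernel of $F_{i}\to F_{i-1}$, and let $\mathbf{F}_{i}$ be a free
$R$-module with $\pi_{0}\mathbf{F}_{i}=F_{i}$.  Starting from
$Y_{0}=\mathbf{F}_{0}$, we choose exact triangles
\[
\Sigma^{i-1}\mathbf{F}_{i}\to Y_{i-1}\to Y_{i}\to
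\Sigma^{i}\mathbf{F}_{i}\qquad(1\leq i\leq q)
\]
such that the composite
$\Sigma^{i-1}\mathbf{F}_{i}\to Y_{i-1}\to\Sigma^{i-1}\mathbf{F}_{i-1}$
induces the differential of $F_{*}$.  This is possible because
sparseness gives $\pi_{i}Y_{i}\cong Z_{i}$ for $0<i<q$.  The spectral
sequence of the filtration of $Y_{q}$ then yields a short exact sequence
\begin{equation}\label{eq-extension}
0\to\omega\otimes_{\Lambda}M\to\pi_{q}Y_{q}\to Z_{q}\to 0,
\end{equation}
whose first map is induced by $\mathbf{F}_{0}\to Y_{q}$.  We claim that
its class in
\[
\Ext^{1}_{\Lambda}(Z_{q},\omega\otimes_{\Lambda}M)\cong
\Ext^{q+2}_{\Lambda}(M,\omega\otimes_{\Lambda}M)
\]
is $\rho_{R}(M)$, up to a sign that depends only on $q$.

To see this, we first lift each $Y_{i}$ to an $\tilde{R}$-module
$\tilde{Y}_{i}$ with the same cells.  This can be done inductively,
because the cofiber of $\tilde{Y}_{i}\to Y_{i}$ has homotopy only in
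degrees at most $i-q$, so that $\pi_{j}\tilde{Y}_{i}\cong\pi_{j}Y_{i}$
for $j>i-q$.  Put $\tilde{Y}=\tilde{Y}_{q}$.  Then
$\pi_{0}\tilde{Y}=M$, the fiber of $\tilde{Y}\to M$ is
$\tau_{\geq q}\tilde{Y}$, and $\Lambda\otimes_{\tilde{R}}\tilde{Y}$ is
the complex $F_{q}\to\dotsb\to F_{0}$.  Applying the octahedral axiom to
\[
\Lambda\otimes_{\tilde{R}}\tilde{Y}\to\Lambda\otimes_{\tilde{R}}M\to M,
\]
we get a fiber sequence
\[
\Lambda\otimes_{\tilde{R}}\tau_{\geq q}\tilde{Y}\to\Sigma^{q}Z_{q}\to
Q\otimes_{\Lambda}M.
\]
Its homotopy sequence in degree $q$ is~\eqref{eq-extension}; the first
maps agree by naturality for $\tilde{Y}_{0}\to\tilde{Y}$ and our
identification of $\pi_{q+1}Q$.  So~\eqref{eq-extension} is classified
by the composite
\[
\Sigma^{q}Z_{q}\to Q\otimes_{\Lambda}M\to
\Sigma^{q+1}\omega\otimes_{\Lambda}M.
\]
Dimension shifting is given by composing with the boundary map
$\Sigma^{-1}M\to\Sigma^{q}Z_{q}$, and this produces
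$\Sigma^{-1}\rho_{R}(M)$.  The claim follows.

Part~(b) is now clear, because a triangulated equivalence carries a
choice of the $Y_{i}$ for $R$ to one for $R'$, and identifies the two
sequences~\eqref{eq-extension}.  For part~(a), the map
$\mathbf{F}_{0}\to N$ that induces $F_{0}\to M$ extends over $Y_{1}$.
It then extends over $Y_{q}$, since $\pi_{i-1}N=0$ for $2\leq i\leq q$.
The resulting map $\pi_{q}Y_{q}\to\pi_{q}N$ splits~\eqref{eq-extension}.
\end{proof}

We next compute the restriction of $\rho_{R}$ to $\Z$.  Since
$\pi_{q-1}R=0$, we have $\pi_{q}(R/p)=\omega/p$.  Let
$v_{1}(R)\in\omega/p$ be the image under the unit map of the usual class
$v_{1}\in\pi_{q}(S/p)$.

\begin{proposition}\label{prop-restriction}
There is a constant $c\in\Fp^{\times}$ such that, for every sparse ring
spectrum $R$, the restriction of $\rho_{R}$ to $\THH^{2p}(\Z;\omega)$ is
$c\,v_{1}(R)\gamma$.
\end{proposition}

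\begin{proof}
Let $\alpha_{1}$ generate $\pi_{q-1}S_{(p)}\cong\Z/p$, and let $T$ be
the Thom spectrum of the corresponding loop map
$\Omega S^{q+1}\to BGL_{1}(S_{(p)})$.  Then $T$ admits a ring map to any
$p$-local ring spectrum in which $\alpha_{1}$ vanishes~\cite{AB}, and in
particular to $R$ and to $MU_{(p)}$.  The spectrum $T$ has one cell in
each nonnegative dimension divisible by $q$, and its $q$-cell is
attached by $\alpha_{1}$.  So $T$ is sparse, with
$\pi_{0}T\cong\pi_{q}T\cong\Zp$.  By naturality, it suffices to show
that $v_{1}(T)$ and $\rho_{T}$ are both nonzero; note that
$\THH^{2p}(\Zp;\Zp)\cong\THH^{2p}(\Z;\Zp)\cong\Z/p$.

The class $v_{1}(T)$ is nonzero because its image in $\pi_{q}(MU/p)$ is
nonzero.  For $\rho_{T}$, we use the formula
\[
\THH(T;\Fp)=\Fp\otimes_{\Zp^{e}}(\Zp\otimes_{T}\Zp).
\]
Together with the definition of $\rho_{T}$, this gives an exact sequence
\[
\THH_{2p}(T;\Fp)\to\THH_{2p}(\Zp;\Fp)
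\xrightarrow{\rho_{T}\cap(-)}(\pi_{q}T)/p.
\]
Now $H_{*}(T;\Fp)$ is polynomial on one generator of degree $q$, so the
B\"okstedt spectral sequence shows that $\THH_{*}(T;\Fp)$ is
concentrated in degrees $0$ and $2p-1$.  The first group is therefore
zero.  The second is not, so $\rho_{T}\neq 0$.
\end{proof}

\section{Modules over power series rings}\label{sec-commutative}

The object of this section is to prove Theorem~\ref{main-C}.  Let $k$ be
a perfect field of characteristic $p$, and let
\[
A=W(k)[[y_{1},\dotsc,y_{d-1}]],\qquad d>2p.
\]
We write $\m$ both for the sequence $(p,y_{1},\dotsc,y_{d-1})$ and for
the maximal ideal that it generates.  Then $\Gamma_{\m}A=\Sigma^{-d}H$,
where
\[
H=A/(p^{\infty},y_{1}^{\infty},\dotsc,y_{d-1}^{\infty}).
\]

\begin{theorem}\label{thm-detect}
Suppose $\rho\in\THH^{2p}(A;A)$ restricts to $a\gamma$ on $\Z$, where
$a\notin pA$.  Then $\rho(V)\neq 0$ for some ordinary $A$-module $V$ of
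finite length.
\end{theorem}

The proof uses a trace map for infinitesimal deformations.  Put
$l=d-2p$, so that $l\geq 1$.  For any commutative ring $B$, put
\[
B_{\eps}=B[\eps_{1},\dotsc,\eps_{l}]/(\eps_{1}^{2},\dotsc,\eps_{l}^{2}).
\]
We regard $B$-bimodules as $B_{\eps}$-bimodules by sending each
$\eps_{i}$ to zero.  As a ring spectrum, $B_{\eps}$ is the smash product
of $B$ with $l$ copies of the pointed monoid $\Pi=\{0,1,\eps\}$.  Hence,
for any $B$-bimodule $N$, we have
\[
\THH(B_{\eps};N)\simeq\THH(B;N)\wedge Y^{\wedge l},
\]
where $Y$ is the cyclic bar construction on $\Pi$ with coefficients in
$S^{0}$.  Apart from the basepoint, $Y$ has a single nondegenerate
simplex $[\eps|\dotsb|\eps]$ in each dimension, and all faces of these
simplices lie at the basepoint.  So $Y=\bigvee_{i\geq 0}S^{i}$.
Projecting each copy of $Y$ to $S^{1}$, we get a map
\[
\kappa\colon\THH(B_{\eps};N)\to\Sigma^{l}\THH(B;N),
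\]
natural in $B$ and $N$.  One should think of $\kappa$ as taking the
coefficient of $d\eps_{1}\dotsm d\eps_{l}$.  For a sequence $f$ in $B$,
we define $\tau$ to be the composite
\begin{multline*}
K(B_{\eps}\on f)\xrightarrow{\tr}\THH(B_{\eps};\Gamma_{f}B_{\eps})\\
\to\THH(B_{\eps};\Gamma_{f}B)\xrightarrow{\kappa}
\Sigma^{l}\THH(B;\Gamma_{f}B).
\end{multline*}
This is natural in $B$ and $f$, and is compatible with the fiber
sequences of Proposition~\ref{prop-trace}(b).  Since $d-l=2p$, we obtain
in particular a homomorphism
\[
\tau\colon K_{0}(A_{\eps}\on\m)\to\THH_{2p}(A;H).
\]
We need the following two facts about it.

\begin{proposition}\label{prop-image}
For every $h\in H[p]$, there is a class $\xi\in K_{0}(A_{\eps}\on\m)$
with $\tau(\xi)=h\mu$.
\end{proposition}

\begin{proposition}\label{prop-vanish}
Suppose $\rho\in\THH^{2p}(A;A)$, and $\rho(V)=0$ for every ordinary
$A$-module $V$ of finite length.  Then $\rho\cap\tau(\xi)=0$ for all
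$\xi\in K_{0}(A_{\eps}\on\m)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm-detect}]
The module $H[p]$ is the injective hull of $k$ over $A/p$, so it is a
faithful $A/p$-module.  Choose $h\in H[p]$ with $ah\neq 0$, and choose
$\xi$ as in Proposition~\ref{prop-image}.  Lemma~\ref{lem-cap} gives
$\rho\cap\tau(\xi)=ah\neq 0$.  By Proposition~\ref{prop-vanish}, some
$\rho(V)$ is nonzero.
\end{proof}

It remains to prove the two propositions.

\begin{proof}[Proof of Proposition~\ref{prop-image}]
We first construct a universal class over $B=\Zp[t]$.  Take $\lambda$ as
in Theorem~\ref{thm-K-input}(a), and consider the product
\[
z_{0}=\lambda\cdot\{1+t\eps_{1}\}\cdot\{1+\eps_{2}\}\dotsm
\{1+\eps_{l}\}\in K_{d-1}(B_{\eps}).
\]
The map from $K_{*}(B_{\eps})$ to
$\THH_{*}(B_{\eps};B)=\pi_{*}(\THH(B)\wedge Y^{\wedge l})$ is a ring
homomorphism.  By Proposition~\ref{prop-trace}(c), it takes the factors
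of $z_{0}$ to $\lambda_{1}$, $t\,d\eps_{1}$, and
$d\eps_{2},\dotsc,d\eps_{l}$.  Up to sign, $d\eps_{i}$ is the inclusion
of $S^{1}$ in the $i$th copy of $Y$.  Therefore
\[
\tau(z_{0})=\pm t\lambda_{1}\in\THH_{2p-1}(B).
\]

The class $\lambda\cdot\{1+t\eps_{1}\}$ is the image of
$\lambda\cdot\{1+\eps\}\in K_{2p}(\Z[\eps],(\eps))$ under the ring map
$\eps\mapsto t\eps_{1}$.  Since $B[1/p]=\Q[t]$,
Theorem~\ref{thm-K-input}(b) shows that $z_{0}$ maps to zero in
$K_{d-1}(B[1/p]_{\eps})$.  So $z_{0}$ lifts to a class
$z\in K_{d-1}(B_{\eps}\on p)$.  As $\Gamma_{p}B=\Sigma^{-1}B/p^{\infty}$,
the class $\tau(z)$ lies in the middle group of the exact sequence
\[
\THH_{2p}(\Q[t])\to\THH_{2p}(B;B/p^{\infty})\to\THH_{2p-1}(B),
\]
and it maps to $\pm t\lambda_{1}$.  So does $(t/p)\mu$.  The first group
is $\Omega^{2p}_{\Q[t]}=0$, and we conclude that
\[
\tau(z)=\pm(t/p)\mu.
\]

Now, for $0\leq j\leq d-1$, put
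\[
A_{j}=A[y_{j+1}^{-1},\dotsc,y_{d-1}^{-1}],\qquad
f_{j}=(p,y_{1},\dotsc,y_{j}),
\]
and let $H_{j}=A_{j}/(p^{\infty},y_{1}^{\infty},\dotsc,y_{j}^{\infty})$.
Then $\Gamma_{f_{j}}A_{j}=\Sigma^{-j-1}H_{j}$, so we have maps
\[
\tau\colon K_{d-1-j}((A_{j})_{\eps}\on f_{j})\to\THH_{2p}(A;H_{j}).
\]
Since $A_{j-1}=A_{j}[1/y_{j}]$, there are boundary maps
\[
\partial_{j}\colon K_{d-j}((A_{j-1})_{\eps}\on f_{j-1})\to
K_{d-1-j}((A_{j})_{\eps}\on f_{j}).
\]
By Proposition~\ref{prop-trace}(b), $\tau$ carries $\partial_{j}$, up to
sign, to the map induced by the quotient map $H_{j-1}\to H_{j}$.

The given element $h\in H[p]$ is the image of $b/p\in H_{0}$ for some
$b\in A_{0}$.  Let $z_{b}$ be the image of $z$ under the ring map
$B\to A_{0}$ that sends $t$ to $b$.  Then $\tau(z_{b})=\pm(b/p)\mu$, so
\[
\tau(\partial_{d-1}\dotsm\partial_{1}z_{b})=\pm h\mu.
\]
Since $A_{d-1}=A$ and $f_{d-1}=\m$, this completes the proof.
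\end{proof}

The class we have just constructed is represented by a complex, and we
need to replace it by modules.  The following lemma is a known argument
from commutative algebra; compare~\cite{RS}.

\begin{lemma}\label{lem-short}
The group $K_{0}(A_{\eps}\on\m)$ is generated by the classes of perfect
complexes $P$ for which $A\otimes_{A_{\eps}}P$ is an ordinary $A$-module
of finite length.
\end{lemma}

\begin{proof}
Let $P$ be a complex of finitely generated free $A_{\eps}$-modules,
concentrated in degrees $[a,b]$, whose homology has finite length.  Let
$C_{L}$ be the Koszul complex over $A_{\eps}$ on
$p^{L},y_{1}^{L},\dotsc,y_{d-1}^{L}$, which lies in degrees $[0,d]$.  We
have
\[
\colim_{L}\Hom(C_{L},P)\simeq\Gamma_{\m}A_{\eps}\otimes_{A_{\eps}}P
\simeq P.
\]
So, for large $L$, there is a map from a finite sum of copies of
$\Sigma^{a}C_{L}$ to $P$ that is surjective on homology in degree $a$.
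If $b-a>d$, its cone is a complex of finitely generated free modules in
degrees $[a,b]$ with no homology in degree $a$.  Since $A_{\eps}$ is
local, the cone is equivalent to such a complex in degrees $[a+1,b]$.
By induction and shifting, our group is generated by complexes $P$ that
lie in degrees $[0,d]$.

For such a $P$, the complex $A\otimes_{A_{\eps}}P$ consists of free
$A$-modules in degrees $[0,d]$ and has homology of finite length.  Since
$A$ has depth $d$, the acyclicity lemma of Peskine and
Szpiro~\cite{PS} shows that this homology is concentrated in degree
zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-vanish}]
By Lemma~\ref{lem-short}, we can assume that $\xi=[P]$, where
$V=A\otimes_{A_{\eps}}P$ is an ordinary module of finite length.  By
Proposition~\ref{prop-trace}(a), the class $\tau(\xi)$ is obtained by
applying $\kappa$ to the trace of a map of $A_{\eps}$-modules
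\[
\phi\colon P\to\Gamma_{\m}A\otimes_{A_{\eps}}P=\Gamma_{\m}A\otimes_{A}V.
\]
The cap product with $\rho$ is induced by the bimodule map
$\Gamma_{\m}A\otimes_{A}\rho$.  Both $\kappa$ and the trace are natural
in the coefficients.  So $\rho\cap\tau(\xi)$ is obtained by applying
$\kappa$ to the trace of the composite
\[
P\xrightarrow{\phi}\Gamma_{\m}A\otimes_{A}V
\xrightarrow{1\otimes\rho(V)}\Sigma^{2p}\Gamma_{\m}A\otimes_{A}V.
\]
This composite is zero by hypothesis.
\end{proof}

\section{Operations in Morava $E$-theory}\label{sec-Morava}

In this section, we extend Theorem~\ref{thm-detect} to the
noncommutative ring of operations in Morava $E$-theory.  We assume
throughout that $n^{2}+n>2p$, which forces $n\geq 2$.

Let $E=E_{n}$ be the Morava $E$-theory of the Honda formal group over
$k=\mathbb{F}_{p^{n}}$.  Thus
\[
E_{0}=W(k)[[u_{1},\dotsc,u_{n-1}]]\quad\text{and}\quad
E_{*}=E_{0}[u^{\pm 1}],
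\]
where $|u|=2$.  We put $w=u^{p-1}$, so that $v_{1}=u_{1}w$ modulo $p$.
The extended stabilizer group is $G=\cO^{\times}\rtimes\Gal(k/\Fp)$,
where the endomorphism ring $\cO$ of the formal group is free of rank
$r=n^{2}$ over $\Z_{p}$.  We use the following two facts, for which
see~\cite{Hovey}.  The ring $\pi_{*}F(E,E)$ is the completed twisted
group ring $E_{*}[[G]]$.  And $E_{*}E/I_{n}^{L}$ is the ring of
continuous functions from $G$ to $E_{*}/I_{n}^{L}$, so that a comodule
killed by a power of $I_{n}$ is the same thing as such an $E_{*}$-module
with a discrete semilinear action of $G$.

The group $C$ of $(p-1)$st roots of unity in $\Z_{p}$ is central in $G$.
It acts trivially on $E_{0}$ and by a faithful character on $u$.  Let
$E'$ be the summand of $E$ defined by averaging over $C$, so that
$E'_{*}=E_{0}[w^{\pm 1}]$, and let $\cE=F(E',E')$ be its endomorphism
ring spectrum.  Then $\pi_{*}\cE=E'_{*}[[G/C]]$.  So $\cE$ is sparse,
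with
\[
\Lambda=\pi_{0}\cE=E_{0}[[G/C]],\qquad
\omega=\pi_{q}\cE=w\Lambda=\Lambda w,\qquad v_{1}(\cE)=u_{1}w.
\]
The last formula holds because the unit of $F(E,E)$ factors through $E$.

\begin{theorem}\label{thm-detect-Morava}
Suppose $\rho\in\THH^{2p}(\Lambda;\omega)$ restricts to $aw\gamma$ on
$\Z$, where $a\in E_{0}$ and $a\notin pE_{0}$.  Then there is a finite
discrete $\Lambda$-module $M$ such that $\rho(M)\neq 0$.  Moreover, $M$
has a finite resolution by finitely generated free modules.
\end{theorem}

We will prove this by restricting to smaller and smaller subgroups.  For
$j\geq 2$, let $U_{j}=1+p^{j}\cO$, regarded as an open subgroup of
$G/C$, and put
\[
\Lambda_{j}=E_{0}[[U_{j}]]\quad\text{and}\quad
\omega_{j}=w\Lambda_{j}=\Lambda_{j}w.
\]
Then $\Lambda$ is free of finite rank as a right $\Lambda_{j}$-module,
and projection to the identity coset is a map of $\Lambda_{j}$-bimodules
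$\omega\to\omega_{j}$.

Choose a basis $b_{1},\dotsc,b_{r}$ of $\cO$, and put
$g_{j,i}=1+p^{j}b_{i}$.  The group $U_{j}$ is uniform, so the map
$\Z_{p}^{r}\to U_{j}$ that sends $(a_{i})$ to
$g_{j,1}^{a_{1}}\dotsm g_{j,r}^{a_{r}}$ is a
homeomorphism~\cite{DDMS}.  It follows that every element of
$\Lambda_{j}$ has a unique expansion
\begin{equation}\label{eq-expansion}
\sum_{\alpha}a_{\alpha}(g_{j,1}-1)^{\alpha_{1}}\dotsm
(g_{j,r}-1)^{\alpha_{r}}\qquad(a_{\alpha}\in E_{0}).
\end{equation}
The ring $\Lambda_{j}$ is an inverse limit of finite local rings with
residue field $k$, and $W(k)$ is central in it.  Its maximal ideal
$\n_{j}$ is generated as a left ideal by the $n+r$ elements $p$,
$u_{i}$, and $g_{j,i}-1$.  So the powers of $\n_{j}$ are open and define
the topology.  We compare $\Lambda_{j}$ with the commutative ring
\[
A=E_{0}[[x_{1},\dotsc,x_{r}]].
\]
This is a ring of the kind considered in Section~\ref{sec-commutative},
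of dimension $d=n^{2}+n$, and we again call its maximal ideal $\m$.

\begin{lemma}\label{lem-approximate}
The rings $\Lambda_{j}$ have the following properties.
\begin{enumerate}
\item[(a)] Fix $L\geq 1$.  For all sufficiently large $j$, there is a
ring isomorphism $\Lambda_{j}/\n_{j}^{L}\cong A/\m^{L}$ under $E_{0}$
that takes $g_{j,i}-1$ to $x_{i}$, and conjugation by $w$ is the
identity on $\Lambda_{j}/\n_{j}^{L}$.
\item[(b)] For all sufficiently large $j$, the same assignment
identifies the associated graded ring $\gr\Lambda_{j}$ with the
polynomial ring $\gr A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\m_{0}$ be the maximal ideal of $E_{0}$.  Take $j\geq L$ so large
that $U_{j}$ acts trivially on $E_{*}/\m_{0}^{L}$.  Then $U_{j}/U_{j+L}$
is a free $\Z/p^{L}$-module on the $g_{j,i}$.  So both $\Lambda_{j}$ and
$A$ map onto the commutative local ring
\[
(E_{0}/\m_{0}^{L})[(\Z/p^{L})^{r}].
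\]
In each case the kernel is the closed ideal generated by $\m_{0}^{L}$
and elements $g^{p^{L}}-1$, where $g-1$ lies in the maximal ideal.
Since $g^{p}-1\in(p,g-1)(g-1)$, both kernels lie in the $L$th power of
the maximal ideal.  This gives the isomorphism in~(a), and the statement
about $w$ holds because $U_{j}$ fixes $w$ modulo $\m_{0}^{L}$.

Taking $L=3$, we see that for large $j$ the leading terms of our $d$
generators commute.  So we get a surjection $\gr A\to\gr\Lambda_{j}$.
By successive approximation, every element of $\n_{j}^{m}$ is a
convergent sum of ordered monomials of degree at least $m$ in these
generators, with Teichm\"uller coefficients.  Such expressions are
unique, by~\eqref{eq-expansion}.  Hence a nonzero sum of this form with
all its terms of degree $m$ cannot lie in $\n_{j}^{m+1}$, and our
surjection is injective.
\end{proof}

Fix a nonprincipal ultrafilter $\cU$ on the set of indices $j$.  The
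\textbf{ultraproduct} of a sequence of spectra $X_{j}$ is
\[
{\textstyle\prod_{\cU}}X_{j}=\colim_{S\in\cU}\prod_{j\in S}X_{j}.
\]
This functor is exact and lax symmetric monoidal, commutes with homotopy
groups, and does not depend on any finite set of terms.  The
ultraproduct of a constant sequence of finite groups is that same group.
Put
\[
\Lambda_{\infty}={\textstyle\prod_{\cU}}\Lambda_{j}\quad\text{and}\quad
\omega_{\infty}={\textstyle\prod_{\cU}}\omega_{j}=w\Lambda_{\infty}.
\]
Lemma~\ref{lem-approximate}(a) gives compatible ring maps
$\Lambda_{\infty}\to A/\m^{L}$, and so a ring map
$\Lambda_{\infty}\to A$.  It also gives a map of
$\Lambda_{\infty}$-bimodules $\omega_{\infty}\to A$ that sends $w$
to~$1$.

\begin{proposition}\label{prop-compare}
Restriction along $\Lambda_{\infty}\to A$ induces isomorphisms
\[
\THH^{*}(A;A)\cong\THH^{*}(\Lambda_{\infty};A)\quad\text{and}\quad
\Ext^{*}_{A}(V,V)\cong\Ext^{*}_{\Lambda_{\infty}}(V,V),
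\]
where $V$ is any $A$-module of finite length.
\end{proposition}

\begin{proof}
We first show that $A\otimes_{\Lambda_{\infty}}k\to k$ is an
equivalence.  Suppose $j$ is large.  Since $\Lambda_{j}$ is complete,
the Koszul resolution of $k$ over $\gr\Lambda_{j}=\gr A$ lifts to a
filtered free resolution $P_{j}$ of $k$ over $\Lambda_{j}$;
see~\cite[V.2.1]{Lazard}.  The ranks of the terms of $P_{j}$ do not
depend on $j$, and its matrices agree with the Koszul matrices modulo
$\n_{j}^{2}$.  So $P=\prod_{\cU}P_{j}$ is a finite free resolution of
$k$ over $\Lambda_{\infty}$, and the matrices of
$A\otimes_{\Lambda_{\infty}}P$ agree with the Koszul matrices modulo
$\m^{2}$.  Give the $i$th term of this last complex the $\m$-adic
filtration shifted by $i$.  Then its associated graded is the Koszul
resolution.  As $A$ is complete, $A\otimes_{\Lambda_{\infty}}P$ is a
resolution of $k$, as required.

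By induction on the length, $A\otimes_{\Lambda_{\infty}}V\simeq V$ for
all $V$ of finite length.  This gives the second isomorphism.  It also
shows that $k\otimes_{\Lambda_{\infty}}k\to k\otimes_{A}k$ is an
equivalence.  For any ring $B$ mapping to $k$, adjunction identifies
maps of $B$-bimodules $B\to\Sigma^{i}k$ with maps of $k$-bimodules
$k\otimes_{B}k\to\Sigma^{i}k$.  So
$\THH^{*}(A;N)\to\THH^{*}(\Lambda_{\infty};N)$ is an isomorphism for
$N=k$.  It is then an isomorphism for $N=A/\m^{L}$ by induction on the
length, and for $N=A$ by passing to the homotopy inverse limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-detect-Morava}]
Let $\rho_{j}\in\THH^{2p}(\Lambda_{j};\omega_{j})$ be the composite
\[
\Lambda_{j}\to\Lambda\xrightarrow{\rho}\Sigma^{2p}\omega\to
\Sigma^{2p}\omega_{j}.
\]
The ultraproduct of these maps is a map of $\Lambda_{\infty}$-bimodules
$\rho_{\infty}\colon\Lambda_{\infty}\to\Sigma^{2p}\omega_{\infty}$.  By
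Proposition~\ref{prop-compare}, its composite with
$\omega_{\infty}\to A$ is the restriction of a class
$\bar{\rho}\in\THH^{2p}(A;A)$.  Each $\rho_{j}$ restricts to $aw\gamma$
on $\Z$.  Hence so does $\rho_{\infty}$, and $\bar{\rho}$ restricts to
$a\gamma$.  Theorem~\ref{thm-detect} now provides an $A$-module $V$ of
finite length with $\bar{\rho}(V)\neq 0$.

By Proposition~\ref{prop-compare} again, $\bar{\rho}(V)$ is still
nonzero as a map of $\Lambda_{\infty}$-modules.  As such it factors
through $\rho_{\infty}(V)$, so $\rho_{\infty}(V)\neq 0$.

Since $V$ is killed by a power of $\m$, Lemma~\ref{lem-approximate}(a)
makes it a $\Lambda_{j}$-module for all large $j$.  As $V$ is finite,
the ultraproduct of these modules is $V$ with its given action of
$\Lambda_{\infty}$.  The natural map
\[
\omega_{\infty}\otimes_{\Lambda_{\infty}}V\to
{\textstyle\prod_{\cU}}(\omega_{j}\otimes_{\Lambda_{j}}V)
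\]
is an equivalence, because each $\omega_{j}$ is free on $w$.  It
identifies $\rho_{\infty}(V)$ with the ultraproduct of the maps
$\rho_{j}(V)$.  So $\rho_{j}(V)\neq 0$ for infinitely many $j$.

Choose a large such $j$, and put $M=\Lambda\otimes_{\Lambda_{j}}V$.
Then $\rho_{j}(V)$ is the composite
\[
V\to M\xrightarrow{\rho(M)}\Sigma^{2p}\omega\otimes_{\Lambda}M=
\Sigma^{2p}\omega\otimes_{\Lambda_{j}}V\to
\Sigma^{2p}\omega_{j}\otimes_{\Lambda_{j}}V,
\]
so $\rho(M)\neq 0$.  The module $M$ is finite and discrete because $V$
is.  Finally, $V$ is an iterated extension of copies of $k$, each of
which has the finite free resolution $P_{j}$, so $M$ has a finite free
resolution as well.
\end{proof}

\section{Realizability and algebraicity}\label{sec-main}

We can now prove the topological results stated in the introduction.  We
keep the notation of Section~\ref{sec-Morava}, and begin with
Theorem~\ref{main-A}(a).

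\begin{theorem}\label{thm-realize}
Suppose $n^{2}+n>2p$.  Then every Landweber exact homology theory of
height $n$ has a finitely presented comodule that is killed by a power
of $I_{n}$ and is not realizable.
\end{theorem}

\begin{proof}
By~\cite[Theorem~C]{HS}, it suffices to treat $E=E_{n}$.  By
Proposition~\ref{prop-restriction}, the class $\rho_{\cE}$ restricts to
$cu_{1}w\gamma$ on $\Z$.  So Theorem~\ref{thm-detect-Morava} gives a
finite discrete $\Lambda$-module $M$, with a finite free resolution,
such that $\rho_{\cE}(M)\neq 0$.  Let $G$ act diagonally on
\[
M_{*}=E_{*}\otimes_{E_{0}}M.
\]
This makes $M_{*}$ an $E_{*}E$-comodule.  It is killed by a power of
$I_{n}$, and it is finitely presented because $E_{*}$ is Noetherian.

Suppose that $M_{*}\cong E_{*}X$ as comodules.  The coaction determines
the action of $G$ on $\pi_{*}(E\wedge X)$, so this isomorphism is
$G$-equivariant.  The spectrum $N=E'\wedge X$ is an $\cE$-module, and
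\[
\pi_{*}N\cong(M_{*})^{C}=E'_{*}\otimes_{E_{0}}M.
\]
The isomorphism $\pi_{0}N\cong M$ commutes with $E_{0}$ and $G$, which
generate a dense subring of $\Lambda$.  Any finite $\Lambda$-module is
killed by a power of $\n_{j}$, and so is discrete.  Hence the
isomorphism is $\Lambda$-linear.  Moreover, $\pi_{i}N=0$ for $0<i<q$,
and $w\colon\pi_{0}N\to\pi_{q}N$ is bijective.
Proposition~\ref{prop-obstruction}(a) now gives $\rho_{\cE}(M)=0$, which
is a contradiction.
\end{proof}

The filtration theorem of Hovey and
Strickland~\cite[Theorem~D]{HS} shows that this comodule is an iterated
extension of suspensions of $E_{*}/I_{n}$, as claimed in
Theorem~\ref{main-A}.  If we take $N=L_{K(n)}(E'\wedge X)$ instead, the
same proof shows that $M_{*}$ is not the Morava module
$\pi_{*}L_{K(n)}(E_{n}\wedge X)$ of any spectrum either.

Next we prove Theorem~\ref{main-B}.  It is here that we need
Theorem~\ref{thm-detect-Morava} for an arbitrary class $\rho$, and not
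only for $\rho_{\cE}$.

\begin{theorem}\label{thm-algebraic}
Suppose $n^{2}+n>2p$, and $\mathcal{T}$ is a thick subcategory of the
stable homotopy category that contains $E_{n}$.  Then $\mathcal{T}$ is
not algebraic.
\end{theorem}

\begin{proof}
Suppose $\mathcal{T}$ is algebraic.  It contains $E'$, and the functor
$F(-,E')$ identifies the opposite of the triangulated subcategory
generated by $E'$ with $\langle\cE\rangle$.  Full triangulated
subcategories and opposites of algebraic categories are algebraic, so
$\langle\cE\rangle$ is algebraic.  Taking the endomorphisms of the
generator in a differential graded model, we obtain a differential
graded ring $R$ and a triangulated equivalence
$\langle\cE\rangle\simeq\langle R\rangle$ that takes $\cE$ to
$R$~\cite{Keller}.

Regard $R$ as a ring spectrum, and identify $\pi_{*}R$ with
$\pi_{*}\cE$.  Then $R$ is sparse.  Its unit factors through the
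Eilenberg--Mac~Lane spectrum $\Z$, so $v_{1}(R)=0$.  By
Proposition~\ref{prop-restriction}, the class
\[
\rho=\rho_{\cE}-\rho_{R}\in\THH^{2p}(\Lambda;\omega)
\]
restricts to $cu_{1}w\gamma$ on $\Z$.  Theorem~\ref{thm-detect-Morava}
therefore gives a module $M$, with a finite free resolution, such that
$\rho_{\cE}(M)\neq\rho_{R}(M)$.  This contradicts
Proposition~\ref{prop-obstruction}(b).
\end{proof}

We end with Theorem~\ref{main-A}(b).  The argument is the usual one
from~\cite{Bousfield,Franke}, and we include it to cover the boundary
case $n^{2}+n=2p-2$.

\begin{proposition}\label{prop-positive}
Suppose $p$ is odd, $n^{2}+n<2p$, and $E$ is Landweber exact of height
$n$.  Then every $E_{*}E$-comodule is realizable.
\end{proposition}

\begin{proof}
We can assume that $E=E(n)$, so that $E_{*}$ and $E_{*}E$ are
concentrated in degrees divisible by $q$.  Call a comodule
\textbf{pure} if it is also concentrated in these degrees.  Every
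comodule is a sum of suspensions of pure ones, so it suffices to realize
those.  Since $n^{2}+n$ is even, we have $n^{2}+n\leq q$, and since $p$
is odd, this implies $p>n+1$.  By~\cite[Theorem~2.4]{Pstragowski}, every
comodule then has injective dimension at most $n^{2}+n$.

We show that each pure comodule $M$ is the homology of an $E$-local
spectrum, by induction on its injective dimension.  An injective
comodule $J$ is the homology of the $E$-local spectrum $X_{J}$ that
represents $\Hom_{E_{*}E}(E_{*}(-),J)$; see~\cite{PP}.  If $M$ is not
injective, choose an exact sequence of pure comodules
\[
0\to M\to J\to M'\to 0
\]
with $J$ injective.  By induction, $M'\cong E_{*}X'$ for an $E$-local
spectrum $X'$.  The Adams spectral sequence
\[
\Ext^{s,t}_{E_{*}E}(J,M')\Longrightarrow[X_{J},X']_{t-s}
\]
converges, since $M'$ has finite injective dimension.  Its $E_{2}$-term
vanishes unless $q$ divides $t$ and $s\leq q$.  The first condition
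rules out $d_{i}$ for $2\leq i\leq q$, and the second rules out all
longer differentials.  So $J\to M'$ is induced by a map $X_{J}\to X'$,
whose fiber realizes $M$.
\end{proof}

\end{document}
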